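# Beating e/(e−1) for Online Packet Scheduling with Deadlines

Claude

*Autonomous unpublished manuscript*

**Abstract.** For online scheduling of weighted packets with deadlines, the optimal deterministic competitive ratio is φ ≈ 1.618. The best known randomized ratio has been e/(e−1) ≈ 1.582 since 2004. We give a randomized algorithm with ratio 10/7 ≈ 1.429 on all instances, against the oblivious adversary. We also give a fractional algorithm with ratio e/2 ≈ 1.359. From it we derive deterministic algorithms with ratio e/2 + o(1) when the bandwidth is large, and when the bandwidth is one and all packet windows are long.

## 1. Introduction

An instance is a finite set of packets. Packet $j$ has an integer release time $r_j$, an integer deadline $d_j\ge r_j$ and a weight $w_j>0$. It is revealed at time $r_j$ and may be sent in one slot of its *window* $[r_j,d_j]$. At most $m$ packets can be sent in each slot. The *bandwidth* $m$ is 1 unless stated otherwise. The goal is to maximize the total weight sent.

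An algorithm is *$R$-competitive* if $\mathrm{OPT}\le R\cdot\mathbb E[\mathrm{ALG}]$ on every fixed instance. Thus the adversary is oblivious.

In the *fractional* (timesharing) version, the algorithm sends amounts $x_{j,t}\ge0$ for $t\in[r_j,d_j]$, subject to $\sum_jx_{j,t}\le m$ and $\sum_tx_{j,t}\le1$. It gains $\sum_{j,t}w_jx_{j,t}$. The offline optimum is unchanged, by the integrality of bipartite matching.

### Previous results

The problem was introduced by Hajek [11] and Kesselman et al. [15].

- **Deterministic algorithms.** Veselý, Chrobak, Jeż and Sgall [18] gave a $\phi$-competitive algorithm. This matches the lower bound of [2, 9, 11], which uses windows of at most two slots.
- **Randomized algorithms.** The best known ratio is $e/(e-1)$, due to Bartal et al. [3] and Chin et al. [8]; see also [13]. The best lower bound is $5/4$, due to Chin and Fung [9]. Better ratios were known only for restricted instances, such as $5/4$ for windows of at most two slots [8] and $4/3$ for agreeable deadlines [12]. The authors of [18] call the randomized case the most prominent remaining problem. A June 2026 paper [10, Table 1] still lists $e/(e-1)$ and $5/4$ as the best bounds.
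- **Large bandwidth.** Chin et al. [8] gave a deterministic algorithm whose ratio tends to $e/(e-1)$ as $m\to\infty$. They also proved a lower bound of $5/4$ for every $m$.

To my knowledge, no ratio below $e/(e-1)$ was known for general instances, even fractionally or for large bandwidth. That ratio is optimal for the more general problem of vertex-weighted online bipartite matching [1, 14].

### New results

**Theorem 1.** For every bandwidth, there is a randomized $10/7$-competitive algorithm.

**Theorem 2.** For every bandwidth, there is a deterministic $e/2$-competitive algorithm for the fractional problem.

**Theorem 3.** There are deterministic algorithms, sending whole packets, with the following ratios:

- (a) $e/2+O\big(\sqrt{\log m/m}\big)$ for bandwidth $m\ge2$;
- (b) $e/2+O\big((\log L/L)^{1/3}\big)$ for bandwidth 1, given a bound $L\ge2$ such that every window has at least $L$ slots.

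Theorem 1 improves on both $\phi$ and $e/(e-1)$ without any restriction on the instance. Theorem 3 shows that the deterministic lower bound $\phi$ needs both small bandwidth and short windows.

### Method and credit

We run the earliest-deadline-first rule simultaneously for every weight threshold. All these runs are encoded by one number per packet, its *residual*, which decreases from the packet's weight towards zero. Whenever its residual decreases, a packet offers part of itself for transmission. The offers are front-loaded: a packet offers more per unit of decrease while its residual is still close to its weight.

Sending the earliest packet above a weight threshold is also the basis of the $e/(e-1)$-competitive algorithm [3, 8]. That algorithm applies the threshold to its own buffer. Our residuals depend only on the input.

For Theorem 1 we round the offers with the scheme of Braverman, Derakhshan, Pollner, Saberi and Wajc [5]. It applies pivotal sampling [17] in order of weight and discards all sampled elements. We need a stronger dependence property than the cylinder bounds proved in [5], called submodular dominance in [16]. We derive it by the convexity argument used for pipage rounding [6, 7].

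The new ingredients are the residuals, the two offer rules and their analyses. Apart from textbook facts, the proofs are self-contained.

## 2. Preliminaries

Write $s^+=\max(s,0)$. Bandwidth $m$ reduces to bandwidth 1 by splitting each slot into $m$ slots. So it suffices to prove Theorems 1 and 2 for $m=1$.

A packet is *pending* if it has been released, has not expired and has not been sent. Given integer capacities $n_t\ge0$, the rule EDF sends in slot $t$ the $n_t$ pending packets with the earliest deadlines, or all pending packets if there are fewer. Ties are broken arbitrarily. The following fact is standard.

**Fact 4.** The number of packets sent by EDF is at least the total amount sent by any fractional schedule with the same capacities.

*Proof.* By integrality, it suffices to compare with integral schedules. Split the slots into slots of capacity one. Take a maximum schedule that agrees with EDF before slot $s$. If EDF is idle at $s$, then so is this schedule.

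Otherwise let EDF send $j$ at $s$. If the schedule sends $j$ later, swap the contents of the two slots. This is feasible because $j$ has the earliest pending deadline. If the schedule never sends $j$, replace the content of slot $s$ by $j$. We obtain a maximum schedule that agrees with EDF through slot $s$, and the claim follows by induction. ∎

## 3. Residuals

Call packet $j$ *live* at time $t$ if $r_j\le t\le d_j$, whether or not it has been sent. Each packet has a *residual* $y_j$, initially $w_j$. In slot $t$, after the arrivals, do the following.

1. List the live packets by deadline, breaking ties by a fixed rule.
2. Call a live packet a *record* if its residual is positive and strictly exceeds the residual of every packet before it in the list. Let $j_1,\dots,j_k$ be the records in list order, and let $z_1<\dots<z_k$ be their residuals. Put $z_0=0$ and $\theta_t=z_k$.
3. For each $i$, lower the residual of $j_i$ from $z_i$ to $z_{i-1}$.

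This process is online and deterministic. It does not depend on which packets our algorithms send. When the slot is fixed, we write $w_i$ for $w_{j_i}$. Note that $z_i\le w_i$.

**Lemma 5.** $\mathrm{OPT}\le\sum_t\theta_t$.

*Proof.* Fix $\lambda\ge0$, and let $Q_\lambda$ be the set of live packets with residual greater than $\lambda$. A packet enters $Q_\lambda$ on release exactly when its weight exceeds $\lambda$.

Consider slot $t$. If $\theta_t\le\lambda$, then $Q_\lambda$ is empty. Otherwise there is a unique $i$ with $z_{i-1}\le\lambda<z_i$. The first packet of $Q_\lambda$ in the list is a record, so it is $j_i$. Step 3 removes $j_i$ from $Q_\lambda$. It removes no other packet, because each later record keeps a residual of at least $z_i>\lambda$.

Hence $Q_\lambda$ is the pending set of EDF run on the packets of weight greater than $\lambda$. This run sends a packet in slot $t$ exactly when $\theta_t>\lambda$. By Fact 4, an optimal schedule sends at most $|\{t:\theta_t>\lambda\}|$ packets of weight greater than $\lambda$. Integrating over $\lambda\ge0$ proves the lemma. ∎

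It therefore suffices to gain a fixed fraction of $\theta_t$ in every slot.

## 4. The fractional algorithm

The map $b\mapsto be^{1-b}$ is an increasing bijection of $[0,1]$. Let $B$ be its inverse, and define
$$\Psi(\rho)=1-(1-B(\rho))^2 .$$
Then $\Psi(0)=0$ and $\Psi(1)=1$. For $0<\rho<1$ and $b=B(\rho)$,
$$\Psi'(\rho)=\frac{2(1-b)}{(1-b)e^{1-b}}=2e^{b-1}.$$

**Algorithm.** In each slot, record $j_i$ offers the amount
$$x_i=\Psi(z_i/w_i)-\Psi(z_{i-1}/w_i).$$
Accept the offers in order of nonincreasing weight until one unit has been sent or the offers are exhausted. The last offer may be accepted in part.

The offers of one packet telescope over time, so they sum to at most 1. The schedule is therefore feasible.

**Proof of Theorem 2.** Fix a slot $t$. If the offers total less than 1, let $\beta=0$. Otherwise let $\beta$ be the weight of the last packet used. In both cases the gain in this slot is
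$$G_t=\beta+\sum_i x_i(w_i-\beta)^+ .$$

For $\lambda\in(z_{i-1},z_i]$, put $b(\lambda)=B(\lambda/w_i)$. With $b=b(\lambda)$ we have $\beta/w_i=(\beta/\lambda)\,be^{1-b}$. Substituting $x_i=\int_{z_{i-1}}^{z_i}\Psi'(\lambda/w_i)\,d\lambda/w_i$ gives
$$G_t=\beta+\int_0^{\theta_t}2\Big(e^{b(\lambda)-1}-\frac{\beta}{\lambda}\,b(\lambda)\Big)^{+}d\lambda. \tag{1}$$

If $\beta=0$, the integrand is at least $2/e$, so $G_t\ge(2/e)\theta_t$.

Suppose $\beta>0$. The inequality $e^s\ge1+s$, with $s=b-1-\ln u$, gives
$$e^{b-1}-ub\ge u\ln(1/u)\qquad(u>0).$$
For $u\le1/e$ and $b\ge0$, it follows that $e^{b-1}-ub\ge e^{b-1}-b/e\ge1/e$. Taking $u=\beta/\lambda$, we see that the integrand in (1) is at least $2/e-D(\lambda)$, where
$$D(\lambda)=\begin{cases}2/e,&0<\lambda\le\beta,\\ 2/e-2(\beta/\lambda)\ln(\lambda/\beta),&\beta<\lambda\le e\beta,\\ 0,&\lambda>e\beta.\end{cases}$$
The function $D$ is nonnegative, because $u\ln(1/u)\le1/e$. Its integral is
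$$\int_0^\infty D(\lambda)\,d\lambda=\frac2e\cdot e\beta-\beta\Big[\ln^2(\lambda/\beta)\Big]_{\beta}^{e\beta}=\beta .$$
Thus $G_t\ge\beta+(2/e)\theta_t-\beta=(2/e)\theta_t$. Summing over $t$ and applying Lemma 5 completes the proof. ∎

## 5. The randomized algorithm

### 5.1 Pivotal sampling

Pivotal sampling rounds a vector $p\in[0,1]^n$ to a random set $T\subseteq\{1,\dots,n\}$.

While at least two coordinates lie strictly between 0 and 1, take the first two such coordinates. The pairs in $[0,1]^2$ with the same sum as these two form a segment. Move to one of its endpoints at random, choosing the probabilities so that expectations are preserved. This makes at least one of the two coordinates integral.

If a single fractional coordinate remains, round it to 1 with probability equal to its value, and to 0 otherwise. Output the set $T$ of coordinates equal to 1.

Recall that a set function $f$ is *submodular* if $f(X)+f(Y)\ge f(X\cup Y)+f(X\cap Y)$ for all $X,Y$. We do not assume monotonicity. The next lemma is known [5, 6, 7, 17], and we include its proof.

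**Lemma 6.**

- (a) For every $\ell$, $\Pr[T\cap\{1,\dots,\ell\}\ne\emptyset]=\min(1,p_1+\dots+p_\ell)$.
- (b) Let $R$ contain each $i$ independently with probability $p_i$. Then $\mathbb Ef(T)\ge\mathbb Ef(R)$ for every submodular $f$.

*Proof.* (a) Let $s=p_1+\dots+p_\ell$. As long as the prefix contains two fractional coordinates, the steps act inside it and preserve its sum. Consider the first moment at which it contains at most one fractional coordinate. If $s\ge1$, some coordinate of the prefix now equals 1. If $s<1$, one coordinate equals $s$ and the others equal 0. Since expectations are preserved, that coordinate ends at 1 with probability $s$.

(b) Let $F(p)=\mathbb Ef(R)$. This function is linear in each coordinate, and submodularity gives $\partial_i\partial_jF\le0$ for $i\ne j$. Hence $F$ is convex in each direction $\mathbf e_i-\mathbf e_j$. By Jensen's inequality, no rounding step decreases the expected value of $F$. At the end, $F$ equals $f(T)$. ∎

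### 5.2 The algorithm

Put $\kappa=\sin1$. For a packet with weight $w$ and residual $y$, define
$$q(y,w)=\arcsin(\kappa y/w)\in[0,1].$$
A newly released packet has $q(w,w)=1$.

The algorithm maintains the residuals and a set $A$ of *available* packets. Every packet joins $A$ on release. In each slot it does the following.

1. For every record $j_i$, compute
$$q_i=q(z_i,w_i),\qquad q_i'=q(z_{i-1},w_i),\qquad p_i=1-q_i'/q_i .$$
2. List the available records by nonincreasing weight. Apply pivotal sampling to their values $p_i$, obtaining a set $T$ of packets.
3. If $T\neq\emptyset$, send a heaviest packet of $T$. Remove all of $T$ from $A$.

Records are live, and a sent packet leaves $A$ permanently. So the schedule is feasible. Unavailable packets continue to take part in the residual process until they expire.

### 5.3 Reduction to independent availability

Fix the instance. All records and all the numbers $q_i,q_i',p_i$ are then deterministic.

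For the analysis, regard unreleased packets as already belonging to $A$, with $y_j=w_j$. Let expired packets keep their last residual and their status in $A$. Neither convention affects the algorithm.

At any moment, let $A^*$ be a random set containing each packet $j$ independently with probability $q(y_j,w_j)$.

**Lemma 7.** At the start of every slot, $\mathbb Ef(A)\ge\mathbb Ef(A^*)$ for every submodular function $f$ on the set of packets.

*Proof.* Initially both sets contain all packets. Suppose the claim holds at the start of a slot. Let $R$ contain each record $j_i$ with probability $p_i$, independently of everything else. Define
$$\tilde f(S)=\mathbb E_R\,f(S\setminus R).$$

For fixed $S$, the function $X\mapsto f(S\setminus X)$ is submodular. So Lemma 6(b) gives $\mathbb E[f(A\setminus T)\mid A]\ge\tilde f(A)$.

For fixed $R$, the function $S\mapsto f(S\setminus R)$ is submodular. So $\tilde f$ is submodular, and the induction hypothesis gives
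$$\mathbb Ef(A\setminus T)\ge\mathbb E\tilde f(A)\ge\mathbb E\tilde f(A^*)=\mathbb Ef(A^*\setminus R).$$

Packets belong to $A^*\setminus R$ independently. Record $j_i$ belongs to it with probability $q_i(1-p_i)=q_i'$, and the other probabilities are unchanged. This is the distribution of $A^*$ at the start of the next slot. ∎

Now fix a slot $t$. By Lemma 6(a), the expected gain in this slot, given $A=S$, is
$$V(S)=\int_0^\infty\min\Big(1,\sum_{i:\ j_i\in S,\ w_i>v}p_i\Big)\,dv .$$
For each $v$, the integrand is a concave function of a nonnegative additive set function. Hence $V$ is submodular, and Lemma 7 yields
$$\mathbb E[\text{gain in slot }t]=\mathbb EV(A)\ge\mathbb EV(A^*). \tag{2}$$

The integral is also the value of filling one unit of capacity in order of weight, taking at most $p_i$ of each record $j_i\in S$. Therefore
$$V(S)=\max\Big\{\sum_iw_i\sigma_i\ :\ 0\le\sigma_i\le p_i\mathbf 1[j_i\in S],\ \ \sum_i\sigma_i\le1\Big\}. \tag{3}$$

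### 5.4 The gain under independence

Let
$$\alpha=\sqrt{17/16},\qquad g(c)=\frac{\sin(\alpha c)}{\alpha}.$$
For $c\in[0,1]$ we have $0\le g(c)\le c$. The analysis rests on the following inequality, which is proved in Section 5.5.

**Lemma 8.** Let $0\le q'<q\le1$ and $p=1-q'/q$. For every $c\in[0,1]$,
$$(\sin q)\,g(c)\ \le\ q\min(p,c)+(\sin q')\Big[q\,g\big((c-p)^+\big)+(1-q)\,g(c)\Big].$$

**Proof of Theorem 1.** Fix a slot $t$. Let $W_i(c)$ be the expected optimum of (3) for $S=A^*$, when only the records $j_1,\dots,j_i$ may be used and the capacity is $c$ instead of 1. We show by induction on $i$ that
$$W_i(c)\ge\kappa z_i\,g(c)\qquad\text{for all }c\in[0,1]. \tag{4}$$

For $i=0$, both sides are zero. For $i\ge1$, consider the following feasible solution. If $j_i\in A^*$, take the amount $\min(p_i,c)$ of $j_i$. Then use the remaining capacity optimally on $j_1,\dots,j_{i-1}$. By independence,
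$$W_i(c)\ge q_i\Big[w_i\min(p_i,c)+W_{i-1}\big((c-p_i)^+\big)\Big]+(1-q_i)\,W_{i-1}(c).$$

By definition, $\kappa z_{i-1}=w_i\sin q_i'$ and $\kappa z_i=w_i\sin q_i$. The induction hypothesis and Lemma 8 now give
$$\begin{aligned}W_i(c)&\ge w_i\Big(q_i\min(p_i,c)+(\sin q_i')\big[q_i\,g((c-p_i)^+)+(1-q_i)\,g(c)\big]\Big)\\&\ge w_i(\sin q_i)\,g(c)=\kappa z_i\,g(c).\end{aligned}$$
This proves (4).

By (2), the expected gain in slot $t$ is at least $W_k(1)\ge\kappa\,g(1)\,\theta_t$. To evaluate the constant, use the Taylor bound
$$\frac{\sin s}{s}\ge1-\frac{s^2}{6}+\frac{s^4}{120}-\frac{s^6}{5040}.$$
At $s^2=1$ it gives $\kappa>0.8414$. At $s^2=17/16$ it gives $g(1)>0.832$. Hence
$$\kappa\,g(1)>0.8414\cdot0.832>0.7 .$$
Summing over $t$ and applying Lemma 5 gives $\mathbb E[\mathrm{ALG}]\ge0.7\cdot\mathrm{OPT}$. ∎

### 5.5 Proof of Lemma 8

If $c\le p$, the left side is at most $qc=q\min(p,c)$. The other term on the right is nonnegative, so the inequality holds.

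Now let $c>p$, and put
$$x=q-q'=qp,\qquad a=\frac{\sin q-\sin q'}{x},\qquad b=\sin q' .$$
Rearranging and dividing by $x$, the claim becomes
$$a\,g(c)+b\,\frac{g(c)-g(c-p)}{p}\le1. \tag{5}$$

**Step 1: eliminating $c$.** The left side of (5) equals $U_1\sin(\alpha c)+U_2\cos(\alpha c)$, where
$$U_1=\frac a\alpha+\frac{b(1-\cos\alpha p)}{\alpha p},\qquad U_2=\frac{b\sin\alpha p}{\alpha p}.$$
Expanding,
$$U_1^2+U_2^2=\frac{a^2}{\alpha^2}+(b^2+abp)\,\frac{2(1-\cos\alpha p)}{(\alpha p)^2}\ \le\ \frac{16}{17}a^2+b^2+abp .$$
By Cauchy–Schwarz, it suffices to show that the last expression is at most 1. Since $p=x+p(1-q)$, this follows by adding the two inequalities
$$a^2+b^2+abx\le1-\frac{a^2x^2}{3}, \tag{6}$$
$$abp(1-q)\le a^2\Big(\frac1{17}+\frac{x^2}{3}\Big). \tag{7}$$

**Step 2: proof of (6).** Put $\mu=(q+q')/2$ and $\xi=x/2$. Then
$$a=\cos\mu\cdot\frac{\sin\xi}{\xi},\qquad b^2+abx=\sin q'\,\sin q=\sin^2\mu-\sin^2\xi .$$
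Consequently,
$$1-a^2-b^2-abx=a^2\Big(\frac{\xi^2}{\sin^2\xi}-1\Big)+\sin^2\xi .$$

Euler's product for the sine gives $\sin\xi/\xi\le e^{-\xi^2/6}$. Hence $\xi^2/\sin^2\xi\ge1+\xi^2/3$. The formula for $a$ gives $\sin\xi\ge a\xi$. The right side is therefore at least
$$a^2\xi^2/3+a^2\xi^2=a^2x^2/3,$$
which proves (6).

**Step 3: proof of (7).** By the mean value theorem, $a\ge\cos q\ge1-q^2/2$. Moreover,
$$\Big(1-\frac{5q}6\Big)\Big(1-\frac{q^2}2\Big)-(1-q)=\frac q{12}\,(2-6q+5q^2)\ge0,$$
because the quadratic factor has negative discriminant. So $(1-q)/a\le1-5q/6$.

Also $b\le q'=q(1-p)$, so $bp\le x(1-p)$. Put $v=\sqrt{5x/6}\in[0,1]$. The AM–GM inequality gives $p+5q/6\ge2v$. Therefore
$$\frac{bp(1-q)}{a}\le x(1-p)\Big(1-\frac{5q}6\Big)\le x(1-v)^2 .$$

It remains to show that $x(1-v)^2-x^2/3\le1/17$. Substituting $x=6v^2/5$,
$$x(1-v)^2-\frac{x^2}3=\frac65\Big(v^2-2v^3+\frac35v^4\Big)\le\frac65\Big(v^2-2v^3+\frac58v^4\Big).$$
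The polynomial in the last parentheses has derivative $\tfrac v2(2-5v)(2-v)$. Its maximum on $[0,1]$ is therefore attained at $v=2/5$, where it equals $6/125$. Finally,
$$\frac65\cdot\frac6{125}=\frac{36}{625}<\frac1{17}.$$
This proves (7) and the lemma. ∎

## 6. Deterministic algorithms

For bounded $m$ or $L$, Theorem 3 follows from the $\phi$-competitive algorithm of [18] by adjusting the constant in $O(\cdot)$. So assume that these parameters are large.

**Proof of Theorem 3(a).** Put
$$\varepsilon=\sqrt{\frac{\ln m}{m}},\qquad K=1+\big\lceil\log_{1+\varepsilon}(m/\varepsilon)\big\rceil=O\big(\sqrt{m\log m}\big),\qquad\gamma=1-\frac Km .$$
For large $m$ we have $\gamma\ge1/2$.

Let class $\ell$ consist of the packets with weights in $[(1+\varepsilon)^\ell,(1+\varepsilon)^{\ell+1})$. Simulate the fractional algorithm of Theorem 2 with bandwidth $m$. Let $X_{\ell,t}$ be the amount of class $\ell$ that it sends in slot $t$, and let FRAC be its total gain.

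In slot $t$, let $h$ be the highest class in which our integral algorithm has a pending packet. Call the classes $\ell\le h-K$ *skipped* in this slot. If nothing is pending, no class is skipped. Set
$$n_{\ell,t}=\begin{cases}0,&\text{if class $\ell$ is skipped in slot }t,\\ \lfloor\gamma X_{\ell,t}\rfloor+1,&\text{otherwise.}\end{cases}$$
Within each class $\ell$, send packets by EDF with capacity $n_{\ell,t}$.

Only the $K$ classes $h-K+1,\dots,h$ can send anything. So at most $\gamma m+K=m$ packets are sent, and the schedule is feasible. We bound FRAC in two parts.

*Skipped classes.* A packet in a skipped class has weight less than
$$(1+\varepsilon)^{h-K+1}\le\frac{\varepsilon}{m}(1+\varepsilon)^h.$$
So in slot $t$ the fractional algorithm gains at most $\varepsilon(1+\varepsilon)^h$ from skipped classes. Our algorithm sends at least one packet of class $h$ in that slot. Hence skipped classes contribute at most $\varepsilon\cdot\mathrm{ALG}$ to FRAC.

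*The remaining gain.* Fix a class $\ell$. Once the run is over, the numbers $n_{\ell,t}$ are fixed capacities, and our algorithm has run EDF with them. Restrict the fractional schedule of class $\ell$ to the slots in which $\ell$ is not skipped, and scale it by $\gamma$. The result respects these capacities.

By Fact 4, our algorithm sends at least $\gamma\sum_tX_{\ell,t}$ packets of class $\ell$, where the sum is over those slots. Weights within a class differ by a factor of at most $1+\varepsilon$. So the remaining gain, over all classes, is at most $\frac{1+\varepsilon}{\gamma}\,\mathrm{ALG}$.

Combining the two parts,
$$\mathrm{OPT}\le\frac e2\,\mathrm{FRAC}\le\frac e2\Big(\varepsilon+\frac{1+\varepsilon}{\gamma}\Big)\mathrm{ALG}=\Big(\frac e2+O\big(\sqrt{\log m/m}\big)\Big)\mathrm{ALG}.\qquad∎$$

**Proof of Theorem 3(b).** Let $M=\lceil L^{2/3}(\ln L)^{1/3}\rceil$. For large $L$ we have $2M<L$. Partition time into blocks of $M$ slots.

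Form a derived instance with bandwidth $M$ and one slot for each block. The derived window of a packet consists of the blocks fully contained in its original window. It is nonempty because $2M<L$.

Every packet is known by the start of its first such block. So we can run the algorithm of part (a) online on the derived instance. We send the at most $M$ packets chosen for a block during that block.

It remains to compare the two optima. Let $S$ be the set of packets in an optimal original schedule. We claim that the derived instance has a fractional schedule that sends the amount $1-2M/L$ of every packet in $S$. Since windows are intervals, it suffices to check Hall's condition on intervals of blocks.

Let $J$ be an interval of blocks that contains the derived windows of $N\ge1$ packets of $S$. Their original windows lie in an interval of $s=M|J|+2M$ slots. Hence $N\le s$ and $L\le s$, and
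$$\Big(1-\frac{2M}L\Big)N\le s-\frac{2Ms}{L}\le s-2M=M|J| .$$
This proves the claim.

The derived optimum is thus at least $(1-2M/L)\,\mathrm{OPT}$. The competitive ratio is at most
$$\frac{e/2+O\big(\sqrt{\log M/M}\big)}{1-2M/L}=\frac e2+O\big((\log L/L)^{1/3}\big).\qquad∎$$

## 7. Concluding remarks

The algorithms of Theorems 1 and 2 never use the numerical deadlines. They need only the list of live packets in deadline order. They therefore also apply to collecting weighted items from a dynamic queue [4], where items are inserted anywhere in a visible queue and expire from its front without warning.

The optimal randomized ratio against the oblivious adversary now lies in $[5/4,\,10/7]$. I do not claim that either $10/7$ or $e/2$ is optimal. Lemma 7 requires a fixed input, so Theorem 1 gives no improvement against an adaptive adversary.
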